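\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cE}{\mathcal{E}}
\title[A Mordell--Lang bound independent of the genus]{A uniform Mordell--Lang bound independent of the genus and applications to torsion points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $X$ be a curve of genus at least two in characteristic zero and $f\colon X\to\PP^1$ a map of degree $d$. We prove that a coset of a subgroup of rank $r$ of the Jacobian contains at most
\[(2d)^A\,2^r\]
points of $X$ at which $f$ is unramified, where $A$ is an absolute constant. The bound does not involve the genus. In particular, on curves of bounded gonality all but a bounded number of the torsion points are ramification points. We obtain a corresponding bound in the Bogomolov conjecture. The proof applies the arithmetic Hodge index theorem on $X\times_{\PP^1}X$ to Green functions which vanish at the ramification points.
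\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth projective curve of genus $g\ge2$ over an algebraically closed field of characteristic zero, $J$ its Jacobian and $D$ a divisor of degree one. Mazur asked whether the number of points $x\in X$ with $x-D$ in a subgroup $\Lambda\subseteq J$ of rank $r$ is bounded in terms of $g$ and $r$. This was proved by Dimitrov--Gao--Habegger \cite{DGH21} and K\"uhne \cite{Kuh21}, and again by Yuan \cite{Yua26}. Yu, Yuan, and Zhou \cite[Theorem 1.2]{YYZ26} found an explicit bound, which implies
\begin{equation}\label{equ_YYZ}
\#\{x\in X\mid x-D\in\Lambda\}\le10^{13}g^8\,2^r.
\end{equation}
Any bound for this set has to grow with $g$, because the $2g+2$ Weierstra\ss{} points of a hyperelliptic curve differ by torsion. We show that, for curves of bounded gonality, ramification is the only source of this growth.

\begin{Thm}\label{mainthm}
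There is an effectively computable absolute constant $A$ with the following property. Let $X$, $J$ and $D$ be as above, let $f\colon X\to\PP^1$ be a morphism of degree $d$, and let $\Lambda\subseteq J$ be a subgroup with $r=\dim_{\mathbb{Q}}\Lambda\otimes\mathbb{Q}<\infty$. Then
\[\#\{x\in X\mid x-D\in\Lambda,\ f\text{ is unramified at }x\}\le(2d)^A\,2^r.\]
\end{Thm}

To our knowledge, all earlier uniform bounds depend on the genus. This includes the bounds of Stoll \cite{Sto19} and of Katz--Rabinoff--Zureick-Brown \cite{KRZB16} for small rank, and the bound of Looper--Silverman--Wilms \cite{LSW21} for torsion points over function fields. Neither $d$ nor $r$ can be removed from Theorem \ref{mainthm}. The $3d$ cusps of the Fermat curve of degree $d$ differ by torsion \cite{Roh77}, and a coordinate function is unramified at $2d$ of them. The curves $y^2=1+\prod_i(t-a_i)$ have arbitrarily many rational points with $y\neq0$. We have not optimized $A$, and we do not know whether a bound linear in $d$ holds.

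Taking for $\Lambda$ the Mordell--Weil group gives a statement about Diophantine equations in which the degree in one of the two variables is irrelevant.

\begin{Cor}
Let $K$ be a number field and $F\in K[t,y]$ an absolutely irreducible polynomial of degree $d$ in $y$, defining a curve of geometric genus at least two with Jacobian $J$. Then
\[\#\left\{(t,y)\in K^2\ \middle|\ F(t,y)=0,\ \tfrac{\partial F}{\partial y}(t,y)\neq0\right\}\le(2d)^A\,2^{\operatorname{rank}J(K)}.\]
\end{Cor}

Taking for $\Lambda$ the torsion subgroup and counting the ramification points gives the following form of the Manin--Mumford conjecture.

\begin{Cor}
If $X$ has a map of degree $d$ to $\PP^1$, then at most $(2d)^A$ of the points $x$ with $x-D$ torsion are unramified for this map. The total number of points with $x-D$ torsion is at most $2g-2+2d+(2d)^A$.
\end{Cor}

The general bound in \cite[Theorem 1.4]{YYZ26} is $3.2\cdot10^{11}g^{17/3}$.

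Our second result concerns the Bogomolov conjecture. We write $|\cdot|^2=2\widehat h_\Theta$ for twice the absolute N\'eron--Tate height of a symmetric theta divisor. Wilms \cite{Wil26} recently proved a lower bound for the Zhang--Kawazumi invariant which is linear in $g$. Together with \cite[Theorem 1.11]{YYZ26}, it gives
\begin{equation}\label{equ_Wilms}
\#\left\{x\in X(\Qb)\ \middle|\ |x-D|^2\le\tfrac1{80g}\right\}\le10^{12}g^{17/3},
\end{equation}
see \cite[Corollary 1.4]{Wil26}. We remove the genus from both the radius and the count.

\begin{Thm}\label{thm_bogomolov}
There is an effectively computable absolute constant $A$ such that, whenever $X$, $D$ and $f$ are defined over $\Qb$,
\[\#\left\{x\in X(\Qb)\ \middle|\ |x-D|^2\le(2d)^{-A},\ f\text{ is unramified at }x\right\}\le(2d)^A.\]
\end{Thm}

We sketch the proof. One reduces to a cover $f\colon X\to Y$ without intermediate curves, where $Y$ has genus at most one and $g$ is large compared to $d$. The relevant size of $f$ is then the average height $H$ of its branch points. If $u$ is the N\'eron function of a difference $x-x'$, the function
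\[|u(y)-u(y')|\]
on $X\times_YX$ vanishes at the many points where the diagonal meets the other components. If $x$ and $x'$ are unramified, it has poles above these two points, and its self-intersection is controlled by $|x-x'|^2$. This allows us to give unramified points non-negative Green functions with controlled self-intersection. Given $N$ points with small differences, the Hodge index theorem then forces the canonical class, the branch divisor and the average of the points to be nearly proportional. We deduce $H\le(2d)^CN^{-1/32}H$, which bounds $N$. Points of large height are handled by Vojta's inequality in the form of \cite{YYZ26}.

Several techniques are borrowed. Replacing points by small discs goes back to Elkies and to Favre--Rivera-Letelier \cite{FRL06}. The use of the energy pairing as a metric follows Fili \cite{Fil17} and DeMarco--Krieger--Ye \cite{DKY20}. Counting small points by the Hodge index theorem is the method of \cite{Zha93,LSW21,YYZ26}, and the division into cones is due to Mumford \cite{Mum65}.

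\section{Adelic divisors}\label{sec_adelic}
Curves are smooth, projective and connected. We work over a totally imaginary number field $K$, enlarged so that the finitely many curves and points under consideration are semistable and rational. The absolute values extend the standard ones of $\mathbb{Q}$, and $\sum_v$ denotes the sum over all places with the weights $[K_v:\mathbb{Q}_v]/[K:\mathbb{Q}]$. Hence all heights and intersection numbers are absolute. At a place $v$, a curve is viewed as a Riemann surface or as a Berkovich curve over $\mathbb{C}_v$. The index $v$ is often omitted. For the potential theory we refer to \cite{Bos99,Thu05}.

An \emph{adelic divisor} $A$ is a real divisor $\operatorname{div}A$ together with Green functions, also denoted by $A$, which define an integrable adelic metric. Its curvature is $c_1(A)=dd^cA+\delta_{\operatorname{div}A}$. Its height function $h_A$ is $\sum_vA(x)$ at points $x$ outside $\operatorname{div}A$. We call $A$ \emph{vertical} if $\operatorname{div}A=0$. A real number is viewed as a vertical divisor supported at the archimedean places. Adelic divisors are stable under maximum, minimum, and pull-back and push-forward by finite maps. The symmetric intersection pairing is
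\begin{equation}\label{equ_pairing}
A\cdot B=h_A(\operatorname{div}B)+\sum_v\int B\,c_1(A).
\end{equation}
Put $A^\pm=\max(\pm A,0)$. Both $A^+$ and $c_1(A^+)$ vanish on the open set where $A^->0$, so that
\begin{equation}\label{equ_plusminus}
A^+\cdot A^-=0.
\end{equation}

For $\deg A=0$, the Hodge index theorem \cite{Zha93,YZ17} reads
\begin{equation}\label{equ_hodge}
\|A\|^2:=-A^2=|\operatorname{div}A|^2+\cE(c_1(A)).
\end{equation}
Here $\cE=\sum_v\cE_v\ge0$ is the energy of a family of measures of mass zero. For a vertical $\psi$, the number $\|\psi\|^2$ is the sum of the Dirichlet integrals $\int|\nabla\psi|^2$, taken with the factor $\frac1{2\pi}$ at the archimedean places, and $|\sum_v\int\psi\,dm|\le\|\psi\|\cE(m)^{1/2}$. We constantly use the triangle inequality for $\|\cdot\|$ and the identity
\[\|A-B\|^2=2A\cdot B-A^2-B^2\qquad(\deg A=\deg B).\]
A finite map $\pi\colon C\to Y$ satisfies $\|\pi^*A\|^2=\deg\pi\,\|A\|^2$ and $\|\pi_*A\|^2\le\deg\pi\,\|A\|^2$. For $A$ on $Y$ we write $A_C=\pi^*A/\deg\pi$.

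Now let $X$ have genus $g\ge2$. We denote by $\omega$ Zhang's admissible canonical bundle, by $\mu$ the admissible measure and by $g_a$ the admissible Green function \cite{Zha93}, with the sign for which $g_a=+\infty$ on the diagonal. Define
\[\varepsilon=\frac{\omega^2}{4g(g-1)},\qquad\omega=(2g-2)\xi+g\varepsilon,\qquad\theta=g\xi+\frac{g\varepsilon}2.\]
Then $\deg\xi=1$ and $\xi^2=0$. We identify $x\in X$ with the vector $x-\operatorname{div}\xi$ in $J(\Qb)\otimes\mathbb{R}$. Let $p,q\colon T\to X$ be two different finite maps, let $\Delta_T$ be the pull-back of the diagonal with the Green function $g_a$, and put $P=p^*\xi+q^*\xi-\Delta_T$. By the formulas for the pull-back of the theta bundle \cite[Theorem 2.10]{Yua26} and the parallelogram law,
\begin{equation}\label{equ_nef}
a^2p^*\theta+b^2q^*\theta+abP\ \text{ is nef, with height function }\tfrac12|a\,p(y)+b\,q(y)|^2,
\end{equation}
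for all $a,b\in\mathbb{R}$. Finally, Zhang's invariants $\varphi_v$ are non-negative \cite{Zha10,Cin11}, and \cite[Theorem 1.2]{Wil22} gives
\begin{equation}\label{equ_phi}
\sum_v\varphi_v\le\frac{2g+1}{g-1}\,\omega^2\le20g^2\varepsilon.
\end{equation}

\section{Discs on the base curve}
Until the proofs of the two theorems, we fix a cover $f\colon X\to Y$ of degree $d\ge2$ which does not factor through an intermediate curve. The base $Y$ is either $\PP^1$ with a coordinate or an elliptic curve with an origin. The constants in $O(\cdot)$ are absolute. We write $a\ll b$ for the one-sided estimate $a\le(2d)^Cb$, and we say that $g$ is \emph{large} if $g\ge(2d)^C$. Here $C$ stands for an effectively computable absolute constant. We assume that $g$ is large.

At each place we define a probability measure $\sigma$ on $Y$, a Green function $k\ge0$ of the diagonal with respect to $\sigma$, a number $\ell_v\ge0$, and a coordinate $w_z$ on a unit disc around each point $z$.
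\begin{itemize}
\item If $Y=\PP^1$, then $\sigma$ is the Fubini--Study measure or the Dirac measure at the Gauss point, and $e^{-k}$ is the chordal distance. The function $w_z$ is the coordinate composed with a chordal isometry in $\mathrm{PGL}_2$ moving $z$ to $0$. We put $\ell_v=1$ at the archimedean places and $\ell_v=0$ elsewhere. We write $h$ for the Weil height.
\item If $Y$ is elliptic, then $\sigma$ is the canonical measure and $k$ is the N\'eron function with infimum $0$. At a finite place, $w_z(z')$ is the parameter of $z'-z$ in the formal group, and $\ell_v=\log^+|j(Y)|_v$. At an archimedean place, write $Y=\mathbb{C}/(\mathbb{Z}+\varpi\mathbb{Z})$ with $\varpi$ in the standard fundamental domain, and put $w_z(z')=2(z'-z)$ and $\ell_v=2\pi\operatorname{Im}\varpi$. We write $h(z)=\frac12|z|^2$.
\end{itemize}
Put $\ell=\sum_v\ell_v\ge1$. Let $L$ be the class of degree one with $c_1(L)=\sigma$ and $L^2=0$, supported at the origin. Then $h_L=h+O(1)$, and $h_L=h$ in the elliptic case.

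Set $\lambda(z,\cdot)=-\log|w_z|$ on the unit disc around $z$, and $\lambda(z,\cdot)=0$ outside. This function is symmetric, and
\begin{equation}\label{equ_ultra}
\lambda(z,z'')\ge\min(\lambda(z,z'),\lambda(z',z''))
\end{equation}
at the finite places. At the archimedean places the same holds after subtracting $2$ on the right. The explicit formulas for N\'eron functions \cite[Chapter VI]{Sil94} give $k=\lambda+O(\ell_v)$. The adelic divisors $k(z,\cdot)$ and $k(z',\cdot)$ have intersection number $O(h(z)+h(z')+\ell)$, also for $z=z'$.

For a family $\tau=(\tau_v)$ of non-negative numbers, almost all zero, we put
\[D(z,\tau)=\{\lambda(z,\cdot)>\tau_v\},\qquad\bar z_\tau=(\lambda(z,\cdot)-\tau_v)^+.\]
The adelic divisor $\bar z_\tau$ has divisor $z$. Its curvature is a probability measure on the boundary of $D(z,\tau)$. For $z\neq z'$ we obtain
\begin{gather}
\sum_v\lambda(z,z')=O(h(z)+h(z')+\ell),\qquad\bar z_\tau^2=-\sum_v\tau_v+O(h(z)+\ell),\label{equ_base1}\\
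\bar z_\tau\cdot L=h_L(z)+O\Big(\sum_{v\mid\infty}e^{-\tau_v}\Big),\qquad\bar z_\tau\cdot\bar z'_{\tau'}\ge\sum_v(\lambda(z,z')-\tau_v)^+.\label{equ_base2}
\end{gather}

The next lemma is a quantitative form of results of Dwork--Robba \cite{DR79} and L\"utkebohmert \cite{Lut93}. Put $a_v=3d\log d$ if $v$ lies above a prime $p\le d$, and $a_v=0$ otherwise. Then $\sum_va_v\ll1$.

\begin{Lem}\label{lem_kummer}
Let $\beta\in Y(\mathbb{C}_v)$ and $s\ge0$, and assume that $D(\beta,s)\setminus\{\beta\}$ contains no branch point. Then each component of $f^{-1}D(\beta,s+a_v)$ is a disc with a coordinate $w$ in which $w_\beta\circ f=w^e$ for some $e\ge1$.
\end{Lem}
\begin{proof}
This is clear at the archimedean places, so let $v$ lie above $p$. Choose a finite set $F\subseteq Y$ which contains the branch points, meets $D=D(\beta,s)$ exactly in $\beta$, and is so large that $\partial D$ lies on the skeleton of $(Y,F)$. Let $\Sigma$ be the minimal skeleton of $(X,f^{-1}F)$.

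On $f^{-1}D$ consider $\psi=-\log\|f^*(dw_\beta/w_\beta)\|$, where the norm is given by the logarithmic differentials on semistable models. The discs attached to $\Sigma$ above $D$ map into $D\setminus\{\beta\}$, so the form has no zeros or poles on them. By the slope formula for differentials \cite{BN16}, $\psi$ has integer slopes, and its outgoing slopes along $\Sigma$ at a point $y$ add up to $2g(y)-2+\operatorname{val}(y)$. This number is non-negative, and it is positive at the vertices. On the legs leading to the points above $\beta$, the slope is zero. On an annulus mapping with degree $m$ onto an annulus around $\beta$, the form has norm at most one and residue $m$. Hence $0\le\psi\le\log d$ above the segment from $\beta$ to $\partial D$, and $\psi=0$ there if $p>d$.

Let $y_0$ be the vertex of the leg leading to a point above $\beta$, and suppose that $f(y_0)\in D$. Starting at $y_0$, we can follow edges on which $\psi$ has slope at least $1$. Such a path cannot close up or enter a leg above $\beta$, so it reaches $f^{-1}(\partial D)$. This is impossible if $p>d$. Otherwise the path has length at most $\log d$. Since $f$ expands lengths by at most $d$, we get $f(y_0)\notin D(\beta,s+d\log d)$.

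Thus, above $D$ if $p>d$, and above $D(\beta,s+d\log d)$ otherwise, every component is a unit disc on which $w_\beta\circ f=cw^e(1+\phi(w))$ with $|\phi(w)|\le|w|$. If $p\nmid e$, we can extract an $e$-th root of $1+\phi$. If $p\mid e$, we can do so on $|w|<|e||p|^{1/(p-1)}$. This increases the depth in $Y$ by at most $2d\log d$.
\end{proof}

We also need a classical estimate of Bloch type.

\begin{Lem}\label{lem_bloch}
Let $u$ be harmonic on the complex unit disc. Assume that for all $a<b$ its Dirichlet integral over $\{a<u<b\}$ is at most $b-a$. Then $u(w)-u(0)=O(|w|)$ for $|w|\le\frac12$.
\end{Lem}
\begin{proof}
We may assume that $u$ is harmonic near the closed disc. Let $M$ be the maximum of $(1-|w|)|\nabla u|$, attained at $w_0$. On the disc of radius $(1-|w_0|)/2$ around $w_0$, the oscillation of $u$ is at most $2M$. The Dirichlet integral over this disc is at least $M^2/8$, because $|\nabla u|^2$ is subharmonic. Hence $M\le16$.
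\end{proof}

\section{The smoothed ramification divisor}
Let $R=\sum_r(e_r-1)r$ be the ramification divisor of $f$, and let $n$ be the number of branch points $\beta$. Then $2g-2\le\deg R\le2g+2d$ and $\deg R/d\le n\le\deg R$. We define
\[H=\ell+\frac1n\sum_\beta h(\beta),\qquad s_v(\beta)=\max_{\beta'\neq\beta}\lambda(\beta,\beta'),\qquad E=\frac1{n^2}\sum_\beta\sum_vs_v(\beta).\]
By \eqref{equ_base1}, we have $E=O(H)$.

A \emph{configuration} consists of unramified points $x_1,\dots,x_N\in X$ with distinct images $z_i$, together with families $\tau_i=(\tau_{i,v})$ as above. At the finite places we require $e^{-\tau_{i,v}}\in|\mathbb{C}_v^\times|$. At the archimedean places we require $\tau_{i,v}\ge2+\log N$ and $|\lambda(z_i,\beta)-\tau_{i,v}|\ge\frac1{4n}$ for all $\beta$. The last condition can be met in any interval of length one. It implies $\lambda(z',\beta)\le\tau_{i,v}+\log(Cn)$ for all $z'\in\partial D(z_i,\tau_i)$. The \emph{size} of the configuration is
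\[S=\sum_{i=1}^N\Big(H+h(z_i)+\log g+\sum_v\tau_{i,v}\Big).\]

Fix a configuration. Put $\tau_v^*=\max_i\tau_{i,v}$, increased by $\log(Cn)$ at the archimedean places. Then $D(\beta,\tau^*)$ meets none of the boundaries $\partial D(z_i,\tau_i)$. Put
\[\tau_v(\beta)=\max\Big(s_v(\beta),\ \tau_v^*,\ \max_{z_i\neq\beta}\lambda(\beta,z_i)\Big)+a_v,\]
increased by $d\log g$ at the archimedean places, and write $\tilde\beta=\bar\beta_{\tau(\beta)}$. By \eqref{equ_base1},
\begin{equation}\label{equ_depth}
\sum_v\tau_v^*\ll S,\qquad\sum_\beta|\tilde\beta^2|\ll g^2E+gS.
\end{equation}
By Lemma \ref{lem_kummer}, each ramification point $r$ above $\beta$ is the centre of a disc $D_r$ above $D(\beta,\tau(\beta))$ on which $f$ is $w\mapsto w^{e_r}$. This disc contains no $x_i$. At an archimedean place the same is true for the concentric disc of $g$ times the radius, whose image lies in $D(\beta,\tau^*)$. Let $\tilde r$ be the adelic divisor given by the Green functions of the discs $D_r$ with pole $r$, extended by zero. Then $f_*\tilde r=\tilde\beta$, and the projection formula gives $e_r\tilde r^2=\tilde\beta^2$. We put
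\[\widehat R_X=\frac1{\deg R}\sum_r(e_r-1)\tilde r.\]

Let $\Gamma$ be the normalization of the union of the components of $X\times_YX$ other than the diagonal, and let $p,q\colon\Gamma\to X$ be the projections. The pull-back of the diagonal to $\Gamma$ consists of $e_r-1$ points above each $r$. They are the centres of the discs $\{(w,\zeta w)\mid w\in D_r\}$ with $\zeta^{e_r}=1\neq\zeta$. We fix a component $T$ of $\Gamma$ which contains $n_T\ge\deg R/d$ of these points. We write $m<d$ for the common degree of $p$ and $q$ on $T$, and $\pi\colon T\to Y$ for the natural map. Let $\widehat R_T$ be the average of the Green functions of the $n_T$ discs.

\begin{Lem}\label{lem_R}
For $C\in\{X,T\}$ we have
\[-\widehat R_C^2\ll E+S/g,\qquad\|\widehat R_C-L_C\|^2\ll H+S/g.\]
\end{Lem}
\begin{proof}
The Green functions of discs with different centres have non-negative intersection number by \eqref{equ_pairing}. So the first estimate follows from \eqref{equ_depth}. By \eqref{equ_base2} we have $\widehat R_C\cdot L_C\ll H$, which gives the second one.
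\end{proof}

The correspondence $T$ defines a graph on a general fibre of $f$. \emph{This graph is connected}: its components are permuted by the monodromy, and $f$ has no intermediate curve.

\section{The capacity of an unramified point}
For two points $x_i\neq x_j$ of a configuration we consider the adelic divisors
\[u=g_a(x_i,\cdot)-g_a(x_j,\cdot),\qquad W_{ij}=\frac{|p^*u-q^*u|}{4m},\qquad V_{ij}=\pi_*W_{ij}\]
on $X$, $T$ and $Y$. The points are unramified and lie in different fibres, so the divisors $p^*x_i$, $q^*x_i$, $p^*x_j$ and $q^*x_j$ on $T$ are pairwise disjoint. Hence $\deg W_{ij}=1$ and $\operatorname{div}V_{ij}=\frac12(z_i+z_j)$.

\begin{Lem}\label{lem_W}
We have $W_{ij}^2\le0$ and $\|W_{ij}-\widehat R_T\|^2\ll|x_i-x_j|^2+E+S/g$.
\end{Lem}
\begin{proof}
By \eqref{equ_plusminus}, we have $16m^2W_{ij}^2=-\|p^*u-q^*u\|^2$. Since $\|u\|=|x_i-x_j|$, this gives $0\le-W_{ij}^2\ll|x_i-x_j|^2$. At a finite place, $u$ is constant on each $D_r$. At an archimedean place, $u$ has flux one through every level set, so it varies by $O(1/g)$ on $D_r$ by Lemma \ref{lem_bloch}. The poles of $W_{ij}$ lie outside the discs. Therefore $\widehat R_T\cdot W_{ij}=\sum_v\int W_{ij}\,c_1(\widehat R_T)=O(1/g)$, and the lemma follows.
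\end{proof}

For an unramified point $x$ with image $z$, let $\bar x_\tau$ be the Dirichlet Green function of $f^{-1}D(z,\tau)$ with pole $x$, extended by zero. This is a non-negative adelic divisor with positive curvature, and $f_*\bar x_\tau=\bar z_\tau$. The number
\[\rho_\tau(x)=\bar z_\tau^2-\bar x_\tau^2=\bar x_\tau\cdot(f^*\bar z_\tau-\bar x_\tau)=h_{\bar x_\tau}(f^*z-x)\]
is non-negative and decreases when $\tau$ increases. We write $\rho(x)=\rho_0(x)$.

\begin{Pro}\label{pro_capacity}
Unramified points $x,x'$ with images $z\neq z'$ satisfy
\[h(z)+h(z')+\rho(x)+\rho(x')\ll H+|x-x'|^2.\]
\end{Pro}
\begin{proof}
Put $H'=H+|x-x'|^2$. Make the two points into a configuration with $\tau_{i,v}=0$ at the finite places and $\tau_{i,v}\le4$ at the others. Let $u$, $W$ and $V$ be as above. Lemmas \ref{lem_R} and \ref{lem_W} give
\[2W\cdot L_T\le\|W-L_T\|^2\ll H'+(h(z)+h(z'))/g.\]
As $V\ge0$, we have $dm\,W\cdot L_T=V\cdot L\ge\frac12(h(z)+h(z'))-O(1)$. Since $g$ is large, we conclude that $h(z)+h(z')$, $V\cdot L$ and $\|V-L\|^2$ are all $\ll H'$.

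Let $\sigma_z=c_1(\bar z_0)$ and $\nu_x=c_1(\bar x_0)$, and similarly for $z'$ and $x'$. By \eqref{equ_base1} and \eqref{equ_base2}, we have $|\bar z_0^2|+\|\bar z_0-L\|^2\ll H'$. Together with $V^2\le2V\cdot L$, this gives $V\cdot\bar z_0\ll H'$. So $\sum_v\int V\,d\sigma_z\ll H'$ by \eqref{equ_pairing}, and the same holds for $z'$.

The graph defined by $T$ is connected, so the oscillation of $u$ on a fibre of $f$ is at most $4mV$. Since $f_*\nu_x=\sigma_z$, we get
\[\sum_v\int u\,d(\nu_x-\nu_{x'})\le\frac1d\sum_v\int f_*u\,d(\sigma_z-\sigma_{z'})+4m\sum_v\int V\,d(\sigma_z+\sigma_{z'}).\]
The curvature of $f_*u$ vanishes, so $(\bar z_0-\bar z_0')\cdot f_*u=(f_*u)^2\le0$. By \eqref{equ_pairing}, this means
\[\sum_v\int f_*u\,d(\sigma_z-\sigma_{z'})\le-\bar z_0^2-\bar z_0'^2+2\sum_v\lambda(z,z')\ll H'.\]
In the same way, $(\bar x_0-\bar x_0')\cdot u=-|x-x'|^2$ gives
\[-\bar x_0^2-\bar x_0'^2\le|x-x'|^2+\sum_v\int u\,d(\nu_x-\nu_{x'})\ll H'.\]
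Adding $\bar z_0^2+\bar z_0'^2$ proves the bound for $\rho(x)+\rho(x')$.
\end{proof}

\section{The intersection with the canonical bundle}
For a configuration we abbreviate $\bar x_i=(\bar x_i)_{\tau_i}$, $\bar z_i=(\bar z_i)_{\tau_i}$ and $\sigma_i=c_1(\bar z_i)$. Note that $\bar x_i\cdot\bar x_j\ge0$ for $i\neq j$. The gain in the next estimate is the square root in the sum over the points.

\begin{Pro}\label{pro_omega}
Assume that, at each place, every point of $Y$ lies in at most $\kappa$ of the discs $D(z_i,\tau_i)$. Then both $g\sum_i\bar x_i\cdot\widehat R_X$ and $\sum_i\bar x_i\cdot\omega$ are
\[\ll g\Big(\kappa\sum_i\rho(x_i)\Big)^{1/2}(H+S/g)^{1/2}+g+S.\]
\end{Pro}
\begin{proof}
Put $\bar x_i'=f^*\bar z_i-\bar x_i$. Its value at a point is the sum of the values of $\bar x_i$ at the other points of the fibre. Since $x_i$ is unramified, $B_i=\min(\bar x_i,\bar x_i')$ is vertical. It vanishes on the support of $f^*\sigma_i$, so that $B_i\cdot(\bar x_i+\bar x_i')=0$. By \eqref{equ_plusminus}, we have $(\bar x_i-B_i)\cdot(\bar x_i'-B_i)=0$. Expanding this gives
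\[\|B_i\|^2=\bar x_i\cdot\bar x_i'\le\rho(x_i).\]
At most $\kappa$ of the gradients of the $B_i$ are non-zero at almost every point. So $B=\sum_iB_i$ satisfies $\|B\|^2\le\kappa\sum_i\rho(x_i)$. Moreover, $L_X\cdot B\le\sum_i\sum_v\int\bar z_i\,d\sigma=O(1)$ by \eqref{equ_base2}.

On each $D_r$, the function $\bar x_i$ is harmonic. It is constant there at the finite places, and it varies by $O(1/g)$ at the archimedean places by Lemma \ref{lem_bloch}. As $\bar x_i'(w)\ge\bar x_i(\zeta w)$ on $D_r$, we have $\bar x_i\le B_i$ on $D_r$ up to the same error. Hence
\[\sum_i\bar x_i\cdot\widehat R_X\le B\cdot\widehat R_X+O(N/g)\le\|B\|\,\|\widehat R_X-L_X\|+O(1+N/g).\]
With Lemma \ref{lem_R}, this proves the first estimate.

Give $\omega_Y$ the metric with $\|dw_z\|(z)=1$ for all $z$. Its curvature is $-2\sigma$ or $0$, so $\omega_Y\cdot\bar z_i\le h_{\omega_Y}(z_i)=-(\bar z_i)_0^2$. The section $df$ of $\omega-f^*\omega_Y$ has divisor $R$. Thus
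\begin{equation}\label{equ_df}
\bar x_i\cdot\omega=\omega_Y\cdot\bar z_i+h_{\bar x_i}(R)-\sum_v\int\log\|df\|\,c_1(\bar x_i),
\end{equation}
and $h_{\bar x_i}(R)=\deg R\cdot(\bar x_i\cdot\widehat R_X)$ by the mean value property. It remains to bound $\|df\|$ from below.

Let $w$ be a coordinate on a unit disc in $X$ with centre $y$. Put $t=1$ at a finite place and $t=\frac12$ at an archimedean place. Let $G=\log^+(t/|w|)$, with curvature $\nu$. Applying Green's formula twice gives
\[\log\|dw\|(y)=\log t+\iint g_a\,d\nu\,d\nu-2\int G\,d\mu.\]
The double integral equals $\cE_v(\nu-\mu)\ge0$. At a finite place, $\mu$ does not charge open discs. At an archimedean place, $g\mu$ is at most the Bergman form of the disc, so $\int G\,d\mu=O(1)$. Thus $\log\|dw\|(y)$ is at least $0$ or $-O(1)$, respectively.

At an archimedean place, let $y$ lie above $\partial D(z_i,\tau_i)$. The disc of depth $\tau_{i,v}+\log(Cn)$ around $f(y)$ contains no branch point, so $-\log\|df\|(y)\le\tau_{i,v}+\log n+O(1)$. At a finite place, the points above $\partial D(z_i,\tau_i)$ are of type 2. The value of $\|df\|$ at such a point is its value at a point $y$ in a general residue class, and $D(f(y),\tau_i)$ contains no branch point. Lemma \ref{lem_kummer} gives $-\log\|df\|(y)\le\tau_{i,v}+a_v$. So the first and the last term in \eqref{equ_df}, summed over $i$, are $\ll S$.
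\end{proof}

We apply this with discs adapted to the points.

\begin{Pro}\label{pro_average}
Let $x_1,\dots,x_N$ be unramified points with distinct images, where $N\ge4$ and $g\ge N^3$. Put $H'=H+\max_{i,j}|x_i-x_j|^2$. The points form a configuration with $\sum_v\tau_{i,v}\ll N^{1/2}H'$ and $S/g\ll H'/N$, for which $\bar x=\frac1N\sum_i\bar x_i$ satisfies
\[\varepsilon+\|\bar x-\xi\|^2+|\bar x^2|+\bar x\cdot\widehat R_X\ll N^{-1/4}H'.\]
In particular, $|\frac1N\sum_ix_i|^2\ll N^{-1/4}H'$.
\end{Pro}
\begin{proof}
By Proposition \ref{pro_capacity}, we have $h(z_i)+\rho(x_i)\ll H'$. Put $\kappa=\lceil N^{1/2}\rceil$, and let $t_{i,v}$ be the $\kappa$-th largest of the numbers $\lambda(z_i,z_j)$ with $j\neq i$. Then
\[\sum_vt_{i,v}\le\frac1\kappa\sum_{j\neq i}\sum_v\lambda(z_i,z_j)\ll N^{1/2}H'.\]
Take $\tau_{i,v}=t_{i,v}$ at the finite places and $\tau_{i,v}\in t_{i,v}+\log N+[2,3]$ at the others. This gives the bounds for $\tau_i$ and $S$. Suppose that several of the discs have a common point, and that $\tau_{i,v}$ is minimal among them. By \eqref{equ_ultra}, the other centres satisfy $\lambda(z_i,z_j)>t_{i,v}$. So there are at most $\kappa$ such discs.

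By Proposition \ref{pro_omega}, both $\bar x\cdot\widehat R_X\ge0$ and $\bar x\cdot\omega/g$ are $\ll N^{-1/4}H'$. Moreover, $-\bar x^2\le-N^{-2}\sum_i\bar x_i^2\ll N^{-1/2}H'$. The identity
\[\|\bar x-\xi\|^2+\bar x^2+\frac{g\varepsilon}{g-1}=\frac{\bar x\cdot\omega}{g-1}\]
now gives the displayed estimate. The last assertion follows from \eqref{equ_hodge}.
\end{proof}

\section{The canonical class as a pull-back}
In this section we show that $\xi$ is close to a pull-back from $Y$ when $\varepsilon$ is small. This is where the Zhang--Kawazumi invariant enters.

\begin{Pro}\label{pro_rigid}
Put $U=\ell+\varepsilon+\|\xi-L_X\|^2$. Then
\[\|\xi-(f_*\xi)_X\|^2\ll(\varepsilon U)^{1/2}+U/g.\]
\end{Pro}
\begin{proof}
Write $U'$ for the right-hand side. On each component of $\Gamma$, let the indices $1$ and $2$ denote the pull-backs by $p$ and $q$. Let $\Delta$ and $P=\xi_1+\xi_2-\Delta$ be as in Section \ref{sec_adelic}. The class $\Theta=\theta_1+\theta_2-P$ is nef. As $p^*L_X=q^*L_X$, we have $2\xi_1\cdot\xi_2=\|\xi_1-\xi_2\|^2\ll U$. Thus $\theta_i^2\ll g^2\varepsilon$ and $\theta_1\cdot\theta_2\ll g^2U$. Taking the degree of \eqref{equ_nef}, and its intersection with $\theta_i$, gives
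\begin{equation}\label{equ_CS}
|\deg P|\le2\deg\theta_i,\qquad|P\cdot\theta_i|\ll g^2U',\qquad\xi_i\cdot\Theta\le\theta_i\cdot\Theta/g\ll gU.
\end{equation}
The height function of $\Theta$ vanishes on the diagonal. Hence the sum of $\Delta\cdot\Theta$ over all components equals $\sum_vJ_v$, where $J_v=\int_\Gamma g_a\,c_1(\Theta)$. We claim that
\begin{equation}\label{equ_J}
-\sum_vJ_v\ll g^2U'.
\end{equation}

First let $v$ be finite. Let $y\mapsto\tilde y$ be the retraction to the reduction graph, which has length $\delta_v$ and canonical divisor $K_v\ge0$. Put $\gamma(y)=g_a(\tilde y,\tilde y)\ge0$ and $c_v=\int\gamma\,d\mu$. The Green function of the graph is positive semi-definite, so
\[g_a(y,y')\ge g_a(\tilde y,\tilde y')\ge-\tfrac12(\gamma(y)+\gamma(y')).\]
Admissibility means that $\gamma=c_v-g_a(K_v,\cdot)$. So the Dirichlet integral of $\gamma$ is $(2g-2)c_v-\gamma(K_v)$, and this lies between $0$ and $(2g-2)c_v$. By the definition in \cite[Theorem 1.3.1]{Zha10},
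\[\varphi_v=-\tfrac14\delta_v+\tfrac14\big((10g+2)c_v-\gamma(K_v)\big)\ge-\tfrac14\delta_v+(2g+1)c_v.\]
Cinkir \cite[Theorem 2.11]{Cin11} proved $\delta_v\le39\varphi_v$. Hence $c_v=O(\varphi_v/g)$. View $\gamma$ as a vertical divisor which is zero at the archimedean places. By \eqref{equ_phi}, we have $\|\gamma\|^2=O(g^2\varepsilon)$ and $\gamma\cdot\xi=O(g\varepsilon)$. On each component, $b=\deg\Theta/\deg\xi_i$ lies in $[0,4g]$, and $\|\Theta-b\xi_i\|^2\le2b\,\xi_i\cdot\Theta\ll g^2U$. Therefore
\[\gamma_i\cdot\Theta=\gamma_i\cdot(\Theta-b\xi_i)+b\,\gamma_i\cdot\xi_i\ll g^2(\varepsilon U)^{1/2}.\]
As $c_1(\Theta)\ge0$, this bounds the contribution of the finite places to \eqref{equ_J}.

Now let $v$ be archimedean, and let $\omega_1,\dots,\omega_g$ be an orthonormal basis of holomorphic forms. On $X\times X$ put
\[\Phi=\frac i2\sum_a\big(\omega_a(y)\wedge\overline\omega_a(y')+\omega_a(y')\wedge\overline\omega_a(y)\big).\]
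The curvature forms of $\Delta$ and $\Theta$ are $h_\Delta=\mu_1+\mu_2-\Phi$ and $h_\Theta=g(\mu_1+\mu_2)-\Phi$. The second one vanishes on the diagonal. The pull-back of $k$ is a Green function of $X\times_YX$ with curvature $h_k=(f^*\sigma)_1+(f^*\sigma)_2-\Phi'$. Here $\Phi'=0$ if $Y=\PP^1$. If $Y$ is elliptic, we choose $\omega_1$ to be a pull-back, and then $\Phi'$ is $d$ times the first summand of $\Phi$. The commutativity of the star product of $g_a$ and $k-g_a$ gives
\[J_v=\int_{X\times X}g_a\,h_k\wedge h_\Theta-\int_{X\times X}k\,h_\Delta\wedge h_\Theta.\]
With $m_{ab}=\frac i2\omega_a\wedge\overline\omega_b$ we have, as in \cite[Section 3]{Wil26},
\[\Phi^2=-2\sum_{a,b}m_{ab}(y)\,\overline m_{ab}(y')\le0,\qquad\varphi_v=2\sum_{a,b}\iint g_a\,m_{ab}(y)\,\overline m_{ab}(y'),\]
and every term of the last sum is non-negative. By the normalization of $g_a$, the first integral in $J_v$ is $\int g_a\,\Phi'\wedge\Phi\ge-d\varphi_v$. In the second one, $k\ge0$ and $h_\Delta\wedge h_\Theta=2g\mu_1\mu_2+\Phi^2\le2g\mu_1\mu_2$. Hence
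\[-J_v\le d\varphi_v+2g\big(\cE_v(f_*\mu-\sigma)+O(\ell_v)\big).\]
Since $\cE(f_*\mu-\sigma)\le\|f_*\xi-L\|^2\le dU$, the claim \eqref{equ_J} follows.

On each component we have $-P^2=(\xi_1+\xi_2)\cdot\Theta-\Delta\cdot\Theta-P\cdot(\theta_1+\theta_2)$. Put $a=-\deg P/\deg\theta_1\in[-2,2]$. By \eqref{equ_CS} and \eqref{equ_J}, the sum of $\|P+a\theta_i\|^2$ over all components is $\ll g^2U'$. The terms are non-negative, so the bound holds on $T$. There $a=(n_T-2m)/(mg)\ge d^{-2}$. Subtracting the classes for $i=1,2$ gives $\|\xi_1-\xi_2\|^2\ll U'$ on $T$.

Finally, let $f_1,\dots,f_d$ be the maps over $Y$ from the Galois closure of $f$ to $X$. We have shown that $\|f_i^*\xi-f_j^*\xi\|^2\ll U'\deg f_1$ whenever $(f_i,f_j)$ factors through $T$. The graph defined by $T$ is connected, so this holds for all $i,j$. The average of the $f_j^*\xi$ is $f_1^*(f_*\xi)_X$, and the proposition follows.
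\end{proof}

\section{The main result for small points}
Let $H_0\ge1$ be the infimum of $H$ over all choices of the coordinate or the origin of $Y$. The following gap principle is the heart of the paper.

\begin{Pro}\label{pro_gap}
There is an integer $N\ll1$, depending only on $d$, such that for large $g$ any $N$ unramified points with distinct images satisfy $\max_{i,j}|x_i-x_j|^2>H_0/N$.
\end{Pro}
\begin{proof}
Suppose that $x_1,\dots,x_N$ violate the inequality, where $g\ge N^3$ and $N$ exceeds a suitable absolute constant. We show that $H\ll N^{-1/32}H$, which bounds $N$.

If $Y$ is elliptic, we take $z_1$ as the origin, so that $h(z_i)\ll H/N$. If $Y=\PP^1$, let $\chi$ be the average height of the cross-ratio of four distinct $z_i$. Sending three suitable points to $0,1,\infty$, we get $\frac1N\sum_ih(z_i)\le\chi$. Zagier \cite{Zag93} proved $h(\alpha)+h(1-\alpha)\ge0.24$ for $\alpha\neq0,1,e^{\pm\pi i/3}$. Hence $\chi\ge\frac1{10}$.

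We use the configuration of Proposition \ref{pro_average}, in which now $H'\le2H$. Put
\[Z=f_*\bar x=\frac1N\sum_i\bar z_i,\qquad\nu=c_1(Z)=\frac1N\sum_i\sigma_i,\qquad\eta=N^{-1/16}H.\]

\emph{Step 1: the branch points have small height for $Z$.} We have $\|\bar x-L_X\|^2=2Z\cdot L/d-\bar x^2\ll H$. So $U\ll H$ in Proposition \ref{pro_rigid}. Combining it with Proposition \ref{pro_average}, we get $\|\bar x-Z_X\|^2\ll N^{-1/8}H$. Since $Z^2=d(\bar x^2+\|\bar x-Z_X\|^2)$, this implies
\begin{equation}\label{equ_Z2}
|Z^2|\ll\eta.
\end{equation}
As $L_X\cdot(Z_X-\bar x)=0$, Lemma \ref{lem_R} gives
\[\widehat R_X\cdot Z_X=\widehat R_X\cdot\bar x+(\widehat R_X-L_X)\cdot(Z_X-\bar x)\ll\eta.\]
We have $\tilde\beta\cdot\bar z_i\ge0$ for $\beta\neq z_i$, and $\tilde\beta\cdot\bar z_i=\bar z_i^2$ for $\beta=z_i$. Since $|\bar z_i^2|/N\ll\eta$, we deduce
\begin{equation}\label{equ_betaZ}
\frac1n\sum_\beta|\tilde\beta\cdot Z|\ll\eta.
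\end{equation}

\emph{Step 2: the branch points do not cluster.} Let $\bar B=\frac1n\sum_\beta\bar\beta_{\tau^*}$. The measure $\nu$ does not charge $D(\beta,\tau^*)$, so $\bar\beta_{\tau^*}\cdot Z=\tilde\beta\cdot Z$. Hence
\[\|\bar B-Z\|^2+\bar B^2=2\bar B\cdot Z-Z^2\ll\eta.\]
On the other hand, \eqref{equ_base1}, \eqref{equ_base2} and \eqref{equ_depth} give $E-\bar B^2\ll S/g\ll\eta$. Therefore
\begin{equation}\label{equ_E}
E+|\bar B^2|+\|\bar B-Z\|^2\ll\eta.
\end{equation}
The average of $h(\beta)$ is $\bar B\cdot L+O(1)$, and $2\bar B\cdot L=\|\bar B-L\|^2+\bar B^2$. So $H\ll\ell+\eta+\|Z-L\|^2$. By \eqref{equ_base2} and \eqref{equ_Z2}, the number $\|Z-L\|^2=2Z\cdot L-Z^2$ is $\ll H$. It is $\ll\chi+\eta$ if $Y=\PP^1$, and $\ll\eta$ if $Y$ is elliptic. We arrive at
\begin{equation}\label{equ_H}
H\ll\begin{cases}\chi+\eta&\text{if }Y=\PP^1,\\ \ell+\eta&\text{if }Y\text{ is elliptic.}\end{cases}
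\end{equation}

\emph{Step 3: the Green functions of the $z_i$ are small on the support of $\nu$.} Lemma \ref{lem_R} and the estimates \eqref{equ_Z2}--\eqref{equ_E} give $\|\widehat R_T-Z_T\|^2\ll\eta$. Lemma \ref{lem_W} then gives $\|W_{ij}-Z_T\|^2\ll\eta$. As $W_{ij}^2\le0$, both $\|V_{ij}-Z\|^2$ and $V_{ij}\cdot Z$ are $\ll\eta$. Since $h_Z(z_i)\ge\bar z_i^2/N$, it follows that $\sum_v\int V_{ij}\,d\nu\ll\eta$.

Let $G_i$ be the Green function of $z_i$ with curvature $\nu$ and $\int G_i\,d\nu=0$ at each place. Then $\psi=V_{ij}-\frac12(G_i+G_j)$ is vertical, and $\|\psi\|^2\ll\eta$ by \eqref{equ_hodge}. Its mean value at $v$ is $\bar\psi=\int V_{ij}\,d\nu$. Let $w$ be the sign of $\psi-\bar\psi$ minus the mean value of this sign. As $|w|\le2$ and $k\ge0$, we have
\[\cE(w\nu)\le4\sum_v\iint k\,d\nu\,d\nu=4\cE(\nu-\sigma)+O(\ell)\ll H.\]
Hence $\sum_v\int|\psi-\bar\psi|\,d\nu=\sum_v\int\psi w\,d\nu\ll(\eta H)^{1/2}$. Since $V_{ij}\ge0$, the same bound holds for $\sum_v\int|G_i+G_j|\,d\nu$. Using three different indices, we conclude that
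\begin{equation}\label{equ_G}
\sum_v\int|G_i|\,d\nu\ll\eta':=N^{-1/32}H.
\end{equation}
Expanding \eqref{equ_Z2} by \eqref{equ_pairing}, we also get
\begin{equation}\label{equ_overlap}
\frac1{N^2}\sum_{i\neq j}\sum_v\bar z_j(z_i)+\frac1N\sum_j\sum_v\int\bar z_j\,d\nu\ll\eta.
\end{equation}

\emph{Step 4: the case $Y=\PP^1$.} Green's formula gives
\[G_i(z_j)=\int G_i\,d\sigma_j+\bar z_j(z_i)-\int\bar z_j\,d\nu.\]
By \eqref{equ_G} and \eqref{equ_overlap}, the average of $\sum_v|G_i(z_j)|$ over $i\neq j$ is $\ll\eta'$. At each place, the logarithm of the absolute value of a cross-ratio is an alternating sum of four of the numbers $G_i(z_j)$. Hence $\chi\ll\eta'$, and $H\ll\eta'$ by \eqref{equ_H}.

\emph{Step 5: the elliptic case.} Let $v$ be a place with $\ell_v>0$. If $v$ is finite, let $\alpha\colon Y\to S^1$ be the retraction to the skeleton, parametrized proportionally to length. If $v$ is archimedean, put $\alpha(z)=\exp(2\pi i\operatorname{Im}z/\operatorname{Im}\varpi)$. Then $\int\alpha\,d\sigma=0$, the Dirichlet integral of $\alpha$ is $4\pi^2/\ell_v$, and $\alpha$ varies by $O(1/N)$ on the closure of each $D(z_i,\tau_i)$.

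Let $b$ be the average of the $\alpha(z_i)$, and consider the complex measure $\nu'=\frac1N\sum_i(\alpha(z_i)-b)\sigma_i$ of mass zero. We have
\[\int\alpha\,d(\nu-\sigma)=b+O(1/N),\qquad\int\overline\alpha\,d\nu'=1-|b|^2+O(1/N).\]
One of these integrals has absolute value at least $\frac12$. The Cauchy--Schwarz inequality gives $\ell_v\le16\pi^2(\cE_v(\nu-\sigma)+\cE_v(\nu'))$. Since $G_i-\bar z_i$ is a potential of $\sigma_i-\nu$, we have
\[\cE_v(\nu')\le\frac4N\sum_i\int(|G_i|+\bar z_i)\,d\nu.\]
Moreover, $\cE(\nu-\sigma)\le\|Z-L\|^2\ll\eta$. So \eqref{equ_G} and \eqref{equ_overlap} give $\ell\ll\eta'$, and again $H\ll\eta'$ by \eqref{equ_H}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_bogomolov}]
Among the factorizations $X\to X'\to\PP^1$ of $f$ in which $X'$ has genus at least two, choose one with $X'\to\PP^1$ of minimal degree. Factor this map as $X'\to Y\to\PP^1$, where $X'\to Y$ has degree at least two and no intermediate curve. Then $Y$ has genus at most one.

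Unramified points of $X$ map to points of $X'$ which are unramified over $Y$, and the push-forward multiplies $|\cdot|^2$ by at most $d$. Keeping only one point above each point of $Y$ loses a factor of at most $d$. It therefore suffices to count points of $X'$ with distinct images in $Y$. If the genus of $X'$ is large, we apply Proposition \ref{pro_gap} and $H_0\ge1$. Otherwise the genus is at most $(2d)^C$, and we apply \eqref{equ_Wilms}.
\end{proof}

\section{The main result for groups of finite rank}
We return to the cover $f\colon X\to Y$ and choose the coordinate or the origin such that $H\le2H_0$. By a \emph{cone} we mean the set consisting of $0$ and the vectors of $J(\Qb)\otimes\mathbb{R}$ which make an angle of at most $40^\circ$ with a given direction. The next lemma replaces Mumford's gap principle. Its threshold does not involve $g$.

\begin{Lem}\label{lem_mumford}
There are $M,Q\ll1$, depending only on $d$, such that for large $g$ no cone contains unramified points $x_0,\dots,x_M$ with distinct images and
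\[QH\le|x_0|^2\le\dots\le|x_M|^2\le g^{1/2}|x_0|^2.\]
\end{Lem}
\begin{proof}
Suppose that such points exist, with $Q\ge1$, and let $i\ge1$. Proposition \ref{pro_capacity} for $x_0$ and $x_i$ gives $h(z_i)+\rho(x_i)\ll|x_i|^2$. Make the single point $x_i$ into a configuration with $\tau_v=0$ at the finite places and $\tau_v\le3$ at the others. Then $-\bar x_i^2\ll|x_i|^2$, and Proposition \ref{pro_omega} gives
\[\frac{\bar x_i\cdot\xi}{|x_i|}\le\frac{\bar x_i\cdot\omega}{(2g-2)|x_i|}\ll H^{1/2}+g^{-1/2}|x_i|\le(Q^{-1/2}+g^{-1/4})|x_0|.\]
The adelic divisor $F=\sum_{i=1}^M\bar x_i/|x_i|$ has degree $w\le M/|x_0|$. Using $\cos^240^\circ>\frac12$ and \eqref{equ_hodge}, we obtain
\[\tfrac12M^2\le\|F-w\xi\|^2=2wF\cdot\xi-F^2\ll(Q^{-1/2}+g^{-1/4})M^2+M.\]
This is impossible once $M$, $Q$ and $g$ exceed a suitable power of $2d$.
\end{proof}

For the largest points we use the quantitative Vojta inequality \cite[Theorem 1.9]{YYZ26}. In our normalization it says that two points with
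\[|x|^2\ge3\cdot10^{18}g^{14/3}\omega^2,\qquad|x'|^2\ge10^{10}g^5|x|^2\]
make an angle whose cosine is at most $(1.01/g)^{1/2}$. For large $g$, a cone therefore contains no two points with $|x|^2\ge g^6\omega^2$ and $|x'|^2\ge g^6|x|^2$.

\begin{Pro}\label{pro_cone}
For large $g$, a finite set of unramified points which have distinct images and lie in one cone has $\ll1$ elements.
\end{Pro}
\begin{proof}
Let $N$, $M$ and $Q$ be as in Proposition \ref{pro_gap} and Lemma \ref{lem_mumford}. Fewer than $N$ of the points satisfy $|x|^2\le H_0/(4N)$.

Suppose that $N'\ge4$ of the points satisfy $H_0/(4N)<|x|^2\le QH$, and that $g\ge N'^3$. The square of the norm of their average is at least $H_0/(8N)$. By Proposition \ref{pro_average}, it is $\ll N'^{-1/4}QH$. This is contradictory for a suitable $N'\ll1$, and $g\ge N'^3$ holds for large $g$. So fewer than $N'$ points lie in this range.

Order the remaining points by their norm. We may assume that there are at least four of them, and we call the fourth one $y$. Proposition \ref{pro_average} for the first four points gives $\varepsilon\ll|y|^2$. Hence $\omega^2\le g^3|y|^2$. If some point satisfies $|x|^2\ge g^9|y|^2$, let $y'$ be the first one. By Vojta's inequality, all later points satisfy $|x|^2\le g^6|y'|^2$. Thus the values $|x|^2$ for $y$ and all later points are covered by $30$ intervals of the form $[t,g^{1/2}t]$. By Lemma \ref{lem_mumford}, each of them accounts for at most $M$ points.
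\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
It suffices to bound the size of a finite set of unramified points whose differences span a space of dimension at most $r$ in $J\otimes\mathbb{Q}$. The curve, the map and the points are defined over a finitely generated $\Qb$-algebra. A general specialization to $\Qb$ keeps the genus and the degree, keeps the points distinct and unramified, and preserves all linear relations. So we may work over $\Qb$.

As in the proof of Theorem \ref{thm_bogomolov}, we pass to a cover $X'\to Y$ without intermediate curves and to points with distinct images in $Y$. This loses a factor of at most $d$ and does not increase $r$. If the genus of $X'$ is at most $(2d)^C$, we conclude by \eqref{equ_YYZ}.

Otherwise the genus is large. The points span a Euclidean space of dimension at most $r+1$. A cap of radius $40^\circ$ covers a proportion of at least $2^{-r}/9$ of its unit sphere. Averaging over the direction, we find a cone which contains at least this proportion of the points. By Proposition \ref{pro_cone}, the number of points is $\ll2^r$.
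\end{proof}

\end{document}
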